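\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{enumerate}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Zloc}{\bbZ_{(5)}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{conv}[theo]{Convention}
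\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\title[Integral Hodge structures of birational varieties]{Integral Hodge structures of birational Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct birational smooth complex projective varieties with trivial canonical bundle whose integral Hodge structures are not isomorphic. They exist in every dimension at least seven and differ by a single flop. In particular, the conjecture that $K$-equivalent varieties have isomorphic Chow motives is false with integral coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

For about thirty years one has known that birational Calabi--Yau varieties have the same Betti numbers, by Batyrev~\cite{Ba}, and isomorphic rational Hodge structures, by Kontsevich's motivic integration~\cite{DL}. A Hodge structure also has a lattice, though, and these methods do not say whether the lattice is preserved. We show that it need not be.

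\begin{maintheo}[See Thm.\,\ref{main} and Cor.\,\ref{alldim}]
For every $n\geqslant7$ there are birational smooth complex projective varieties $X$ and $X'$ of dimension~$n$, with trivial canonical bundles, such that
$$
H^6(X,\bbZ)/\tors\qquad\text{and}\qquad H^6(X',\bbZ)/\tors
$$
are not isomorphic as Hodge structures. In particular, the integral Chow motives of $X$ and $X'$ are not isomorphic.
\end{maintheo}

The isomorphisms excluded here are arbitrary ones. They are not required to respect a polarization or the cup product, nor to be related to the birational map.

To explain the context, recall that two smooth projective varieties are \emph{$K$-equivalent} if their canonical bundles agree on a common resolution. Birational varieties with trivial canonical bundle are the basic example. Wang~\cite{Wa} conjectured that $K$-equivalent varieties have isomorphic Chow motives, by a correspondence obtained from the closure of the graph by adding correction terms. In the classical cases no denominators are needed. Threefold flops preserve integral Hodge structures, by Koll\'ar~\cite{Ko}. So do birational maps of hyperk\"ahler manifolds, by Huybrechts~\cite{Hu}; see Rie\ss~\cite{Ri} for their Chow rings. Motives were compared for ordinary flops by Lee, Lin and Wang~\cite{LLW}, and for stratified Mukai flops by Fu and Wang~\cite{FW}. Our theorem disproves the integral form of the conjecture, already at the level of Hodge structures. It does not bear on the form with rational coefficients. Note also that our varieties are not simply connected.

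\smallbreak

The difficulty is that comparing $X$ and $X'$ through a common blow-up gives an isomorphism only after adding a direct summand. Cancellation can fail for integral Hodge structures, as Shioda~\cite{Sh} observed for abelian varieties; see Efimov~\cite{Ef} for the role of this question in the Grothendieck ring of varieties. We have to make such a failure happen inside a flop.

We start from the five-dimensional flop of Abuaf and Segal~\cite{Se}, of type $C_2$ in the list of Kanemitsu~\cite{Kan}. It replaces a projective space $P=\bbP^3$ by a quadric~$Q$. The self-intersections of $P$ and $Q$ are divisible by~$5$, and the graph of the flop sends $[P]$ to $-3[Q]$. Everything will come from the fact that
$$
-3\not\equiv\pm1\pmod 5.
$$
To exploit this, we build a family of such flops in which the exceptional locus contributes a Hodge structure~$V$ that is glued, at the prime~$5$, to a Hodge structure~$W$ unaffected by the flop. We arrange that $V$ and $W$ occur only once in $H^6(X)$ and have only scalar endomorphisms. An isomorphism $H^6(X')\simeq H^6(X)$, composed with the graph, would then act by $\pm3$ on~$V$ and by $\pm1$ on~$W$. This would undo the gluing.

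\smallbreak

The paper is organized as follows. Section~\ref{flop_sec} computes the effect of the flop on cohomology. Section~\ref{cover_sec} places it in a Calabi--Yau fivefold with an automorphism of order five. The gluing is detected in Section~\ref{torus_sec}, at the fixed points of this automorphism. In Section~\ref{mono_sec} we control endomorphisms by the fourth moment method of Larsen and Katz~\cite{Kat}. The varieties $X$ and $X'$ are defined in Section~\ref{constr_sec} and distinguished in Section~\ref{main_sec}. Section~\ref{final_sec} collects consequences.

All varieties are over~$\bbC$, and $\bbP(-)$ denotes the space of lines.

\section{Geometry of the five-dimensional flop}
\label{flop_sec}

We recall the flop of~\cite{Se} and compute the intersection numbers that we need.

\begin{defi}
Let $U$ be a symplectic vector space of dimension four. Let $P=\bbP(U)$, let $Q$ be the quadric threefold of Lagrangian planes in~$U$, and let $F$ be the variety of flags $\ell\subset\Lambda$ with $\ell\in P$ and $\Lambda\in Q$. It has projections $p:F\to P$ and $q:F\to Q$. We also write $\ell$ and $\Lambda$ for the tautological bundles, and set
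$$
N=\ell^{\otimes2}\otimes(\ell^\perp/\ell)\ \text{ on }P,
\qquad
N'=\Lambda\otimes\det\Lambda\ \text{ on }Q.
$$
Then $\bbP(N)=F=\bbP(N')$. In both descriptions $\cO(-1)$ is $\ell\otimes\det\Lambda$. Its dual $\cL$ is very ample.
\end{defi}

\begin{lemm}
\label{chern}
Let $x=c_1(\ell^\vee)$, $k=c_1(\Lambda^\vee)$ and $\xi=c_1(\cL)=x+k$. Then
$$
c_1(N)=-4x,\quad c_2(N)=5x^2,\qquad c_1(N')=-3k,\quad \deg\big(k\cdot c_2(N')\big)=5.
$$
The class $x$ has degree one on the fibers of~$q$, and $k$ has degree one on those of~$p$.
\end{lemm}

\begin{proof}
Since $U/\ell^\perp\simeq\ell^\vee$, we have $c(\ell^\perp/\ell)=(1-x^2)^{-1}=1+x^2$. Since $U/\Lambda\simeq\Lambda^\vee$, we have $k^2=2c_2(\Lambda)$. Hence $c_2(N)=x^2+4x^2$ and $c_2(N')=c_2(\Lambda)+2k^2$, and we use $\deg k^3=2$. The fibers of $q$ and $p$ map to lines in $P$ and~$Q$.
\end{proof}

\begin{defi}
Let $Z_0=\bbP_P(N\oplus\cO)$ and $Z_0'=\bbP_Q(N'\oplus\cO)$. They contain $P$ and $Q$ as zero sections. Blowing up either zero section gives $\tilde Z_0=\bbP_F(\cL^{-1}\oplus\cO)$. Contracting it gives the projective cone $\bar Z_0$ over $(F,\cL)$. So we have an $\Sp(U)$-equivariant diagram of birational morphisms
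\begin{equation}
\label{square}
\vcenter{\xymatrix@R=1.4em{
\tilde Z_0\ar[r]\ar[d] & Z_0'\ar[d]\\
Z_0\ar[r] & \bar Z_0\,.
}}
\end{equation}
We denote by $L$ the hyperplane bundle of $\bar Z_0$, as well as its pull-backs. Its space of sections, the \emph{linear forms}, is $H^0(F,\cL)\oplus\bbC z$. Here $z$ is the invariant equation of the divisor at infinity, a copy of~$F$.
\end{defi}

By Lemma~\ref{chern}, $\det N\simeq\omega_P$ and $\det N'\simeq\omega_Q$. Therefore
\begin{equation}
\label{canonical}
\omega_{Z_0}\simeq L^{-3}\qquad\text{and}\qquad\omega_{Z_0'}\simeq L^{-3}.
\end{equation}

We now let the flop vary in a family.

\begin{nota}
\label{family}
Let $S$ be a smooth projective variety with a symplectic bundle of rank four. Let $E$, $E'$ and $D$ be the associated bundles with fibers $P$, $Q$ and~$F$, with projections $p:D\to E$, $q:D\to E'$, $r:E\to S$ and $r':E'\to S$. The classes $x$ and $k$ are defined on $E$ and~$E'$.

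Suppose given embeddings $i:E\to X$ and $i':E'\to X'$ in smooth projective varieties, whose normal bundles restrict to $N$ and $N'$ on the fibers. Suppose that the blow-ups $\pi:\tilde X\to X$ and $\pi':\tilde X\to X'$ along them have the same source and the same exceptional divisor $j:D\to\tilde X$, on which they induce $p$ and~$q$. We set
$$
\Phi=\pi'_*\pi^*,\qquad \alpha=i_*r^*,\qquad \lambda(a)=r_*(x\cdot i^*a),
$$
and symmetrically $\Phi'=\pi_*\pi'^*$, $\alpha'=i'_*r'^*$ and $\lambda'(a)=r'_*(k\cdot i'^*a)$. These maps are defined on integral cohomology, and are morphisms of Hodge structures up to Tate twists.
\end{nota}

\begin{prop}
\label{graph}
With the above notation, in integral or rational cohomology:
\begin{enumerate}[\indent(a)]
\item $\lambda\alpha=5$ and $\lambda'\alpha'=5$.
\item $\Phi\alpha=-3\alpha'$ and $\Phi'\alpha'=-2\alpha$.
\item If $i^*a=0$ then $\Phi'\Phi a=a$. If $i'^*a'=0$ then $\Phi\Phi'a'=a'$.
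\end{enumerate}
\end{prop}

\begin{proof}
Part~(a) is the self-intersection formula together with Lemma~\ref{chern}.

For~(b), the excess intersection formula gives $\pi^*i_*(b)=j_*(e\cdot p^*b)$, where $e$ is the first Chern class of $p^*N_{E/X}/\cO(-1)$. On a fiber $F$ it restricts to $\xi-4x$, which has degree $1-4$ on the fibers of~$q$. As $rp=r'q$, we get
$$
\Phi\alpha(\eta)=i'_*q_*(e\cdot q^*r'^*\eta)=-3\,\alpha'(\eta).
$$
In the other direction the excess class restricts to $\xi-3k$, of degree $1-3$ on the fibers of~$p$.

For~(c), write $\pi^*a=\pi'^*a'+j_*q^*c$ by the blow-up formula. Then $a'=\Phi a$. Applying $q_*j^*$ gives $q_*p^*i^*a=-c$. So $c=0$ and $\Phi'a'=\pi_*\pi^*a=a$. The second assertion is symmetric.
\end{proof}

\section{Double covers with an automorphism of order five}
\label{cover_sec}

We pass to a double cover of~\eqref{square}, compatible with a particular element of~$\Sp(U)$.

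\begin{nota}
Choose a basis $(e_j)_{j\in\bbF_5^\times}$ of $U$ such that $e_i$ and $e_j$ are orthogonal unless $i+j=0$. Let $g\in\Sp(U)$ act on $e_j$ with \emph{weight}~$j$, that is, by $\zeta^j$ for a fixed primitive fifth root of unity~$\zeta$. Let $\Gamma=\langle g\rangle$.

The fixed points of $\Gamma$ on $P$ are the four points $[e_j]$. At $[e_j]$, the weights of $\ell^\perp/\ell$ are $\pm2j$, so the weights of $N\oplus\cO$ are $4j,0,0$. Hence
\begin{equation}
\label{fixed}
Z_0^\Gamma=C_1\sqcup C_2\sqcup C_3\sqcup C_4\sqcup\Sigma\,.
\end{equation}
Here $C_j$ is a line through $[e_j]$, on which $L$ has degree one. The set $\Sigma$ consists of the four flags $\langle e_j\rangle\subset\langle e_j,e_{2j}\rangle$ in the divisor at infinity.
\end{nota}

\begin{lemm}
\label{linear}
The common zero locus on $\bar Z_0$ of the $\Gamma$-invariant linear forms is~$\Sigma$. The morphism $\varpi$ which they define on $\bar Z_0\smallsetminus\Sigma$ has fibers of dimension at most one.
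\end{lemm}

\begin{proof}
The zero locus lies in $F=\{z=0\}$ and is stable under the diagonal torus of~$\Sp(U)$. This torus fixes the eight flags $\langle e_j\rangle\subset\langle e_j,e_{\pm2j}\rangle$, where $\cL^{-1}$ has weight $2j\pm2j$. At such a flag, all invariant linear forms vanish if and only if this weight is nonzero. So the torus-fixed points of the zero locus are those of~$\Sigma$.

If the zero locus were infinite, it would contain a torus-stable curve. In a flag variety, such a curve joins two fixed points which differ by a reflection of the Weyl group. But the rotations of the Weyl group act on the indices by powers of~$2$, so $\Sigma$ is an orbit of the rotation subgroup. Hence the zero locus is finite, and equals~$\Sigma$.

Given a fiber of~$\varpi$, choose an invariant linear form which does not vanish on it. On the closure of the fiber this form vanishes only at points of~$\Sigma$. So that closure has dimension at most one.
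\end{proof}

\begin{lemm}
\label{smooth}
Let $\cS=H^0(\bar Z_0,L^6)^\Gamma$. Every $s\in\cS$ vanishes on~$\Sigma$. The open subset $\cS^\circ\subset\cS$ of those $s$ whose divisor is smooth and avoids the vertex is not empty.
\end{lemm}

\begin{proof}
The weight of $L^6$ at a point of $\Sigma$ is nonzero, whence the first claim. By Lemma~\ref{linear} there are no other base points, so Bertini's theorem applies outside~$\Sigma$. At a point of~$\Sigma$, choose a linear form $u$ which is an eigenvector of~$g$ and does not vanish there. Then $u^5z$ belongs to $\cS$ and has nonzero differential at that point.
\end{proof}

\begin{defi}
Let $s\in\cS^\circ$ and let $R$ be its divisor. We define $Z$, $Z'$, $\tilde Z$ and $\bar Z$ as the double covers $w^2=s$ of the four varieties of~\eqref{square}, inside the total space of~$L^3$. The first three are smooth. The group
$$
G=\Gamma\times\langle\iota\rangle,\qquad \iota(w)=-w,
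$$
acts on all of them. The preimage of $P$ in $Z$ consists of two copies $P_1,P_2$ of~$P$, which are stable under $\Gamma$ and exchanged by~$\iota$. Likewise we have $Q_1,Q_2\subset Z'$.
\end{defi}

\begin{prop}
\label{CY}
The varieties $Z$ and $Z'$ carry nowhere vanishing holomorphic $5$-forms, fixed by $g$ and negated by~$\iota$. The two points of $Z$ above $[e_j]$ lie in the same connected component of~$Z^\Gamma$.
\end{prop}

\begin{proof}
The bundle $\omega_Z$ is the pull-back of $\omega_{Z_0}\otimes L^3$, which is trivial by~\eqref{canonical}. The group $\Gamma$ acts on its sections through a character of $\Sp(U)$, hence trivially. The involution acts by $-1$ because $Z_0$ is rational. The same holds for~$Z'$.

An automorphism of order five cannot exchange two points. So the preimage of $C_j$ in $Z$ is fixed pointwise by~$\Gamma$. It is connected because $C_j$ meets~$R$.
\end{proof}

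\begin{conv}
For cohomology with coefficients in $\Zloc$ or~$\bbQ$, a superscript $-$ denotes the direct summand on which $\iota$ acts by~$-1$.
\end{conv}

\begin{prop}
\label{cohomology}
The groups $H^m(Z,\Zloc)^-$ are torsion-free, and vanish unless $m=4,5,6$. For $m=4$ and $m=6$ they have rank one, and $\Gamma$ acts trivially on them. The group $H^6(Z,\Zloc)^-$ has a generator $\sigma$ with $\sigma|_{P_1}=x^3$, and $[P_1]-[P_2]$ spans $H^4(Z,\bbQ)^-$. The analogous statements hold for~$Z'$.
\end{prop}

\begin{proof}
We use coefficients in~$\Zloc$. Let $Z^\circ\subset Z$ and $\bar Z^\circ\subset\bar Z$ be the open sets $w\neq0$. Since $\iota$ acts trivially on the ramification divisor, the Gysin sequence gives $H^m(Z)^-=H^m(Z^\circ)^-$. The variety $\bar Z^\circ$ is affine of dimension five, so it has the homotopy type of a CW complex of dimension at most five~\cite{Ha}. It is obtained from $Z^\circ$ by collapsing $P_1$ and $P_2$ to two points. Hence $H^m(Z^\circ,P_1\sqcup P_2)=0$ for $m\geqslant6$, and restriction gives
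\begin{equation}
\label{restriction}
H^m(Z)^-\simeq H^m(P_1\sqcup P_2)^-\simeq H^m(P)\qquad\text{for }m\geqslant6.
\end{equation}
By Poincar\'e duality, $H^m(Z)^-$ has the same rank as $H^{10-m}(Z)^-$ and the same torsion as $H^{11-m}(Z)^-$. This gives the assertions on ranks and torsion. The class $[P_1]-[P_2]$ is $\Gamma$-invariant and restricts to $5x^2\neq0$ on~$P_1$. The proof for $Z'$ is identical.
\end{proof}

\begin{defi}
We set $T=H^5(Z,\bbQ)^{\Gamma,-}$ and $T'=H^5(Z',\bbQ)^{\Gamma,-}$.
\end{defi}

\begin{lemm}
\label{rank}
We have $\dim T\geqslant4$.
\end{lemm}

\begin{proof}
By Proposition~\ref{cohomology},
$$
2-\dim T=\chi(Z/\Gamma)-\chi(Z_0/\Gamma)=\tfrac15\big(\chi(Z_0\smallsetminus R)+4\chi(Z_0^\Gamma\smallsetminus R)\big).
$$
We may take $s$ general. Then $R$ contains $\Sigma$ and meets each $C_j$ in six points, so $\chi(Z_0^\Gamma\smallsetminus R)=-16$.

Write $y=k-x$. Then $H^*(F,\bbZ)=\bbZ[x,y]/(x^2+y^2,x^2y^2)$, the class of a point is $x^3y$, and the Chern roots of the tangent bundle are $x-y$, $x+y$, $2x$, $2y$. This gives $c_1=2\xi$, $c_2=2\xi^2$, $\xi^4=24$ and $\xi c_3=28$. A smooth divisor $\{f=0\}$ in $|\cL^6|$ therefore has Euler characteristic
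$$
6\cdot28-6^2\cdot48+6^3\cdot48-6^4\cdot24=-22296.
$$
We can compute $\chi(R)$ on the smooth divisor $z^6=f$, which is a cyclic cover of~$F$. So $\chi(R)=6\cdot8+5\cdot22296$. As $\chi(Z_0)=12$, we find $\dim T=22318$.
\end{proof}

\section{The mapping torus}
\label{torus_sec}

The next proposition is the source of the gluing announced in the Introduction.

\begin{nota}
Let $g$ act on the circle $S^1$ by a rotation of order five, and let $M=(Z\times S^1)/\Gamma$. This is a closed oriented manifold of dimension eleven, on which $\iota$ acts. Pull-back to $Z\times S^1$ and the K\"unneth formula give
\begin{align}
H^5(M,\bbQ)^-&=\big(H^4(Z,\bbQ)^-\otimes H^1(S^1)\big)\ \oplus\ T,\label{dec5}\\
H^6(M,\bbQ)^-&=H^6(Z,\bbQ)^-\ \oplus\ \big(T\otimes H^1(S^1)\big).\label{dec6}
\end{align}
\end{nota}

\begin{prop}
\label{nonsplit}
The projector onto the first summand of~\eqref{dec5} does not preserve the lattice $H^5(M,\Zloc)^-/\tors$.
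\end{prop}

We first prove a statement about Borel equivariant cohomology.

\begin{lemm}
\label{nolift}
The class $\sigma$ is not in the image of $H^6_\Gamma(Z,\Zloc)^-\to H^6(Z,\Zloc)^-$.
\end{lemm}

\begin{proof}
Suppose that $\tilde\sigma$ is a lift, and write $H^*(B\Gamma,\Zloc)=\Zloc[t]/(5t)$. The restriction of $\tilde\sigma$ to a fixed point lies in $\bbF_5\,t^3$ and depends only on the component of $Z^\Gamma$ containing that point. It changes sign when the point is moved by~$\iota$. By Proposition~\ref{CY}, it vanishes at the four fixed points of~$P_1$.

By the projective bundle formula, we have
$$
\tilde\sigma|_{P_1}=x^3+a_1x^2t+a_2xt^2+a_3t^3\qquad(a_i\in\bbF_5),
$$
where $x$ is now the equivariant Chern class of~$\ell^\vee$. At $[e_j]$, the class $x$ restricts to $-jt$. So we have found a monic cubic polynomial over $\bbF_5$ with four distinct roots, which is absurd.
\end{proof}

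\begin{proof}[Proof of Proposition~\ref{nonsplit}]
Suppose that the projector preserves the lattice. The decompositions~\eqref{dec5} and~\eqref{dec6} are dual under Poincar\'e duality on~$M$, which is perfect modulo torsion. So the projector onto the first summand of~\eqref{dec6} preserves $H^6(M,\Zloc)^-/\tors$. The invariant class $\sigma$ lifts to $M$ by the Wang sequence. Projecting a lift, we obtain $b\in H^6(M,\Zloc)^-$ whose pull-back to $Z\times S^1$ is $\sigma\otimes1$. This equality holds with coefficients in $\Zloc$, because $H^*(Z,\Zloc)^-$ is torsion-free.

We extend $b$ to the Borel construction. View $S^1$ as the $1$-skeleton of $E\Gamma=S^\infty$, with the cell structure whose chain complex is the periodic resolution. Its differentials are alternately $g-1$ and $\nu=1+g+\dots+g^4$. Let $K$ be the anti-invariant part of the singular cochain complex of $Z$ with coefficients in~$\Zloc$. Up to signs, a class in $H^6_\Gamma(Z,\Zloc)^-$ is represented by cochains $c_m\in K^m$, $0\leqslant m\leqslant6$, such that
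$$
dc_6=0,\quad dc_5=(g-1)c_6,\quad dc_4=\nu c_5,\quad dc_3=(g-1)c_4,\quad\dots,\quad 0=(g-1)c_0.
$$
A class on $M$ is represented by a pair $(c_6,c_5)$ satisfying the first two equations. Its pull-back to $Z\times S^1$ has K\"unneth components $[c_6]$ and $[\nu c_5]$.

For the class $b$ we thus have $[c_6]=\sigma$ and $[\nu c_5]=0$, so $c_4$ exists. Now $(g-1)c_4$ is a cocycle killed by~$\nu$. On $H^4(K)\simeq\Zloc$ the operator $\nu$ is multiplication by~$5$, which is injective. So this cocycle is exact and $c_3$ exists. The remaining equations can be solved because $H^m(K)=0$ for $m\leqslant3$. This contradicts Lemma~\ref{nolift}.
\end{proof}

\section{Monodromy}
\label{mono_sec}

As $s$ varies in $\cS^\circ$, the spaces $T=T_s$ form a polarizable variation of Hodge structure of weight five. We show that a very general one has only scalar endomorphisms.

\begin{rema}
\label{hodge}
We use the following standard facts.
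\begin{enumerate}[\indent(i)]
\item The monodromy representation on the rational cohomology of a smooth projective family is semisimple~\cite{D1}.
\item The group $H^m_c$ of a variety has weights at most~$m$, and the Leray spectral sequence with compact supports is compatible with weights~\cite{D1,Sa}.
\item In a polarizable variation of Hodge structure of even weight admitting a lattice, the Hodge classes of a very general fiber form a subrepresentation of the monodromy, on which it acts through a finite group; see~\cite[\S7]{D2}.
\end{enumerate}
\end{rema}

\begin{defi}
A quadruple $(y_1,\dots,y_4)$ of points of $\bar Z_0\smallsetminus\Sigma$ is \emph{dependent} if every $s\in\cS$ which vanishes at three of its entries vanishes at the remaining one.
\end{defi}

\begin{lemm}
\label{dependent}
Every dependent quadruple lies in $\Theta_1\cup\Theta_2$, where:
\begin{itemize}
\item $\Theta_1\subset\bar Z_0^4$ consists of the quadruples which split into two pairs, each contained in a $\Gamma$-orbit;
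\item $\Theta_2$ is the closure of the locus $\varpi(y_1)=\dots=\varpi(y_4)$.
\end{itemize}
Moreover $\dim\Theta_2\leqslant8$.
\end{lemm}

\begin{proof}
Suppose that $\varpi(y_1)$ differs from the three other images. For $i=2,3,4$, choose an invariant linear form vanishing at $y_i$ but not at~$y_1$. The square of their product shows that the quadruple is not dependent.

So, after renumbering, a dependent quadruple outside $\Theta_2$ satisfies $\varpi(y_1)=\varpi(y_2)\neq\varpi(y_3)=\varpi(y_4)$. Choose an invariant linear form $a$ which vanishes at $y_3,y_4$ but not at $y_1,y_2$. The group $\Gamma$ acts linearly on the chart $a\neq0$ of the ambient projective space. By Noether's bound, its invariants there are generated in degree at most five. If $y_1\notin\Gamma y_2$, some invariant polynomial of degree at most five therefore vanishes at $y_2$ but not at~$y_1$. Homogenized to degree six, it becomes divisible by~$a$, so it also vanishes at $y_3$ and~$y_4$. This contradicts dependence. Hence $y_1\in\Gamma y_2$, and similarly $y_3\in\Gamma y_4$.

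Finally, $\dim\Theta_2\leqslant5+3$ by Lemma~\ref{linear}.
\end{proof}

\begin{prop}
\label{moment}
The monodromy invariants of $T^{\otimes4}$ have dimension at most three.
\end{prop}

\begin{proof}
Let $d=\dim\cS$. Consider the fourth fiber power of the family of the $\bar Z$ over all of~$\cS$:
$$
\cY=\big\{(s,y_1,w_1,\dots,y_4,w_4)\ \big|\ s\in\cS,\ y_i\in\bar Z_0,\ w_i\in L^3_{y_i},\ w_i^2=s(y_i)\big\}.
$$
It is finite over $\cS\times\bar Z_0^4$. Let $\cY^\circ$ be its part over~$\cS^\circ$. Let $\varepsilon$ be the character of $G^4$ which is trivial on $\Gamma^4$ and equals $-1$ on each of the four involutions. We use rational coefficients and compute $H_c^{2d+20}(\cY)^\varepsilon$ in two ways.

\smallbreak
\noindent\textit{Projection to $\cS$.} For $s\in\cS^\circ$, compare $\bar Z$ with $Z$ by the long exact sequence of the pair $(Z,P_1\sqcup P_2)$. On anti-invariant parts, restriction is onto in degree four and bijective in degrees at least six, by Proposition~\ref{cohomology} and~\eqref{restriction}. So $H^m(\bar Z)^{\Gamma,-}$ equals $T$ for $m=5$ and vanishes for $m>5$. The Leray spectral sequence then gives
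$$
H_c^{2d+20}(\cY^\circ)^\varepsilon=H_c^{2d}(\cS^\circ,T^{\otimes4}).
$$
This is the space of coinvariants of $T^{\otimes4}$, twisted by $\bbQ(-d)$. It is pure of weight $2d+20$, while $H_c^{2d+19}(\cY\smallsetminus\cY^\circ)$ has smaller weights. Hence it injects into $H_c^{2d+20}(\cY)^\varepsilon$. By semisimplicity, it has the same dimension as the space of invariants.

\smallbreak
\noindent\textit{Projection to $\bar Z_0^4$.} Consider the fiber over a quadruple outside $\Theta_1\cup\Theta_2$. We claim that one of the four involutions acts trivially on its cohomology with compact supports. If some $y_i$ lies in~$\Sigma$, then $w_i=0$ and the claim is clear. Otherwise, by Lemma~\ref{dependent}, some $s_0\in\cS$ vanishes at three of the points and not at the fourth, say~$y_1$. The equation $w_1^2=s(y_1)$ can then be solved for the coordinate of $s$ along~$s_0$, which occurs in no other equation. So the fiber is a product with the affine line of coordinate~$w_1$, and the claim follows.

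The $\varepsilon$-part of the cohomology is therefore unchanged if we replace $\cY$ by its part over $\Theta_1\cup\Theta_2$. This closed subset has dimension $d+10$. Its group $H_c^{2d+20}$ is thus the permutation module on its components of that dimension, which all lie over~$\Theta_1$.

The part over $\Theta_1$ is the union of the $G^4$-translates of three copies of the second fiber power, one copy for each way of forming two pairs. The second fiber power has a single component of dimension $d+10$. Indeed, over the dense open set of pairs of points which impose independent conditions on~$\cS$, forgetting $s$ makes it an affine bundle over an irreducible variety. So the components form at most three orbits under~$G^4$. Each orbit contains $\varepsilon$ at most once in its permutation module.
\end{proof}

\begin{coro}
\label{scalar}
For very general $s\in\cS^\circ$, every endomorphism of the rational Hodge structure $T$ is a scalar.
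\end{coro}

\begin{proof}
The polarization is alternating, and gives a decomposition
$$
\End(T)(-5)\simeq T\otimes T=\bbQ(-5)\oplus\textstyle\bigwedge_0^2T\oplus\Sym^2T
$$
of variations of Hodge structure. The three summands are nonzero by Lemma~\ref{rank}. By Proposition~\ref{moment}, the commutant of the monodromy on $T\otimes T$ has dimension at most three. So the summands are irreducible and pairwise non-isomorphic. By Remark~\ref{hodge}\,(iii), the space of Hodge classes is a sum of some of them.

The step $\mathrm{Fil}^3T_\bbC$ of the Hodge filtration is Lagrangian, hence of dimension at least two. Its exterior and symmetric squares give nonzero elements of $\mathrm{Fil}^6$ in the last two summands. So neither of them consists of Hodge classes.
\end{proof}

\section{Construction of the sevenfolds}
\label{constr_sec}

From now on, we fix $s$ as in Corollary~\ref{scalar}. We use two elliptic curves. The first realizes the mapping torus algebraically. The second makes the anti-invariant cohomology recognizable from the Hodge structure alone.

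\begin{defi}
Let $(B,C)$ be a pair of elliptic curves, very general with respect to~$s$. Choose points $b_5,b_2\in B$ of orders five and two. Let $G$ act on $Z\times C\times B$ by
$$
g\cdot(v,c,b)=(gv,\ c,\ b+b_5),\qquad \iota\cdot(v,c,b)=(\iota v,\ -c,\ b+b_2).
$$
This action is free. We define
$$
X=(Z\times C\times B)/G,
$$
and we define $X'$ and $\tilde X$ in the same way from $Z'$ and~$\tilde Z$. On the cohomology of $X$ and~$X'$, the superscript $-$ refers to the involution induced by $\iota$ on the first factor alone.
\end{defi}

\begin{prop}
The smooth projective sevenfolds $X$ and $X'$ have trivial canonical bundles. They are related as in Notation~\ref{family}, with $S=C\times B/\Gamma$.
\end{prop}

\begin{proof}
By Proposition~\ref{CY}, the product of the volume forms of the three factors is $G$-invariant. The center of the blow-up $\tilde X\to X$ is
$$
\big((P_1\sqcup P_2)\times C\times B\big)/G=C\times(P\times B)/\Gamma.
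$$
This is the projective bundle of the symplectic bundle $C\times(U\times B)/\Gamma$ over~$S$. The other center and the exceptional divisor are described likewise. The normal bundles are as required because the double covers are \'etale near $P$ and~$Q$.
\end{proof}

\begin{prop}
\label{pieces}
There is a decomposition of rational Hodge structures
$$
H^6(X,\bbQ)=\bbQ(-3)^{\oplus m}\oplus V\oplus W,\qquad H^6(X,\bbQ)^-=V\oplus W,
$$
for some~$m$, where
$$
V=\alpha\big(H^1(C,\bbQ)\otimes H^1(B/\Gamma,\bbQ)\big)\qquad\text{and}\qquad W=T\otimes H^1(C,\bbQ).
$$
We have $\dim V=4$ and $i^*W=0$. The same holds for~$X'$, with summands $V'$ and~$W'$. Every Hodge morphism between these cohomology groups, or between their anti-invariant parts, respects the decompositions. The Hodge structures $V$ and $W$ have only scalar endomorphisms.
\end{prop}

\begin{proof}
We take $G$-invariants in the K\"unneth formula. Translations act trivially on the cohomology of~$B$. The $\iota$-invariant cohomology of $Z$ is that of~$Z_0$, which is of Tate type. It gets multiplied by even cohomology of~$C$, hence in degree six by even cohomology of~$B$. This gives the Tate summand.

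The anti-invariant cohomology of $Z$ gets multiplied by $H^1(C)$. By Proposition~\ref{cohomology}, it contributes
$$
([P_1]-[P_2])\otimes H^1(C)\otimes H^1(B)\qquad\text{and}\qquad T\otimes H^1(C).
$$
These are $V$ and~$W$. We have $i^*W=0$ because $H^5(P)=0$.

Now let $B$ and $C$ vary, with $s$ fixed. By Remark~\ref{hodge}\,(iii), the Hodge morphisms in question commute with a subgroup of finite index of $\SL_2(\bbZ)\times\SL_2(\bbZ)$, acting on $H^1(B)$ and $H^1(C)$. Hence they commute with $\SL_2\times\SL_2$. The three summands are the isotypic components for this group, and $V$ is absolutely irreducible. A Hodge endomorphism of $W$ comes from one of~$T$, so it is a scalar by Corollary~\ref{scalar}.
\end{proof}

\begin{nota}
Let $H$ be the intersection of $V\oplus W$ with the lattice $H^6(X,\bbZ)/\tors$. Let $V_\bbZ=V\cap H$ and $W_\bbZ=W\cap H$. We define $H'$, $V'_\bbZ$ and $W'_\bbZ$ similarly.
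\end{nota}

\begin{lemm}
\label{glued}
The projector of $V\oplus W$ onto $V$ does not preserve $H\otimes\Zloc$.
\end{lemm}

\begin{proof}
We use coefficients in~$\Zloc$, so that $H\otimes\Zloc=H^6(X)^-/\tors$. Let $X_1=(Z\times B)/\Gamma$. Then $X$ is the quotient of $X_1\times C$ by a free involution, and translation by $b_2$ is homotopic to the identity of~$X_1$. As $2$ is invertible, we get
$$
H^6(X)^-=H^5(X_1)^-\otimes H^1(C).
$$
Choose an isomorphism of Lie groups $B\simeq S^1\times S^1$ which takes $b_5$ into the first factor. Then $X_1\simeq M\times S^1$. So $H^5(M)^-\otimes H^1(C)$ is a direct summand of $H^6(X)^-$. On its rational span, our projector is the projector of Proposition~\ref{nonsplit} tensored with the identity of the free module~$H^1(C)$. That proposition concludes.
\end{proof}

\begin{lemm}
\label{index}
The map $\Phi$ induces an isomorphism $W_\bbZ\simeq W'_\bbZ$. It maps $V_\bbZ$ onto a sublattice of $V'_\bbZ$ of index $3^4\cdot5^a$, for some $a\geqslant0$.
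\end{lemm}

\begin{proof}
Both $\Phi$ and $\Phi'$ preserve the lattices and the decompositions. They are mutually inverse on $W$ and $W'$ by Proposition~\ref{graph}\,(c).

Let $A=H^1(C,\bbZ)\otimes H^1(B/\Gamma,\bbZ)$, a direct summand of rank four of $H^2(S,\bbZ)$. Since $\lambda$ is integral and $\lambda\alpha=5$, we have
$$
\alpha(A)\subset V_\bbZ\subset\tfrac15\,\alpha(A),
$$
and similarly for~$V'_\bbZ$. The assertion now follows from $\Phi\alpha=-3\alpha'$.
\end{proof}

\section{Main result}
\label{main_sec}

It remains to confront the last two lemmas.

\begin{theo}
\label{main}
The integral Hodge structures $H$ and $H'$ are not isomorphic. Neither are $H^6(X,\bbZ)/\tors$ and $H^6(X',\bbZ)/\tors$.
\end{theo}

\begin{proof}
By Proposition~\ref{pieces}, an isomorphism of the second kind restricts to one of the first kind. So suppose that $f:H'\to H$ is an isomorphism of Hodge structures, and consider the endomorphism
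$$
\gamma=f\circ\Phi:H\longrightarrow H.
$$
By Proposition~\ref{pieces}, $f$ maps $V'_\bbZ$ onto $V_\bbZ$ and $W'_\bbZ$ onto~$W_\bbZ$. Moreover $\gamma$ acts on $V$ and on $W$ by scalars, which are integers.

By Lemma~\ref{index}, $\gamma$ is bijective on $W_\bbZ$, so it acts on $W$ by~$\pm1$. On $V$ it acts by an integer $c$ with $c^4=3^4\cdot5^a$. Hence $c$ is either $\pm3$ or a multiple of~$5$. In both cases $c^2-1$ is prime to~$5$. Therefore
$$
\frac{\gamma^2-1}{c^2-1}
$$
is an endomorphism of $H\otimes\Zloc$. It is the identity on $V$ and zero on~$W$. This contradicts Lemma~\ref{glued}.
\end{proof}

\section{Corollaries and examples}
\label{final_sec}

We first complete the proof of the statement given in the Introduction.

\begin{coro}
\label{alldim}
Let $n\geqslant7$ and let $J$ be a very general principally polarized abelian variety of dimension $n-7$. Then $X\times J$ and $X'\times J$ are birational and have trivial canonical bundles. Their Hodge structures $H^6(-,\bbZ)/\tors$ are not isomorphic. In particular, they are $K$-equivalent, and their integral Chow motives are not isomorphic.
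\end{coro}

\begin{proof}
As in Proposition~\ref{pieces}, a Hodge isomorphism commutes with the groups $\SL(H^1(C))$ and $\Sp(H^1(J))$. Consider the largest subrepresentation of $H^6(X\times J,\bbQ)$ on which the second group acts trivially and the first has no invariants. It is contained in the sum of the spaces $H^{6-2m}(X,\bbQ)^-\otimes H^{2m}(J,\bbQ)$. By Proposition~\ref{cohomology}, the anti-invariant cohomology of $X$ vanishes in degrees at most four. So this subrepresentation is $V\oplus W$, and its integral part is~$H$. The isomorphism would thus identify $H$ with~$H'$, against Theorem~\ref{main}.

Finally, mutually inverse integral correspondences of degree zero induce mutually inverse morphisms of integral Hodge structures.
\end{proof}

No single prime can tell $H$ from~$H'$.

\begin{coro}
There are injective Hodge morphisms $H\to H'$ with cokernels of orders $81$ and~$16$. Hence $H$ and $H'$ become isomorphic after localization at any prime.
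\end{coro}

\begin{proof}
On $V\oplus W$, the projector onto $V$ is $\alpha\lambda/5$. So $V_\bbZ\oplus W_\bbZ$ has $5$-power index in~$H$, and similarly for~$H'$. By Lemma~\ref{index}, the index of $\Phi(H)$ in $H'$ is $3^4$ times a power of~$5$. But $\Phi'\Phi$ is $6$ on $V$ and $1$ on~$W$, so this index divides~$6^4$. It is therefore~$81$. The integral morphism $\Phi+\alpha'\lambda$ agrees with $\Phi$ on~$W$ and with $-\frac23\Phi$ on~$V$. So its image has index~$16$.
\end{proof}

\begin{exam}
If one insists on correspondences supported on the fiber product over the contraction, the obstruction is already visible on the fivefolds $Z_0$ and~$Z_0'$. Consider the closure of the graph, plus any integral $5$-cycle supported on $P\times Q$. Since $[P]$ restricts to $5x^2$ on~$P$, this correspondence sends $[P]$ to $(-3+5m)[Q]$ for some integer~$m$. The class $[P]$ is primitive, because $P$ meets each fiber of $Z_0\to P$ transversally in one point. So the correspondence is not invertible over~$\bbZ$. Yet $Z_0$ and $Z_0'$ are cellular with the same Betti numbers, so their integral motives are isomorphic. Sections~\ref{cover_sec} to~\ref{constr_sec} serve to exclude such accidental isomorphisms.
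\end{exam}

\begin{rema}
Symplectic bundles are locally trivial in the Zariski topology, and $P$ and $Q$ have the same class in the Grothendieck ring of varieties. Hence $[X]=[X']$ in that ring, without any localization or completion. So no invariant which factors through that ring distinguishes our two varieties.
\end{rema}

\begin{rema}
We do not know whether the Main Theorem has an analogue for simply connected Calabi--Yau varieties, nor whether it holds in dimensions four to six.
\end{rema}

\end{document}
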